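\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\mm}{\mathbf m}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tf}{\textsc{f}}
\newcommand{\gep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
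\newcommand{\cZ}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Disordered pinning and roughness]{Pinning and disorder relevance for planar interfaces:
infinite order transition and roughening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a two dimensional lattice interface which collects independent random rewards and penalties where its height is close to zero. For the Gaussian free field, Lacoin proved that the localization transition is of infinite order. We show that this behavior is caused by roughness and does not require a Gaussian law. For every real valued gradient field with a uniformly convex potential, and for the integer valued Gaussian field at every temperature at or above its roughening point, the quenched free energy at distance $h$ from criticality satisfies
$$\exp\left(-C|\log h|/h\right)\le \tf(\beta,h)\le \exp\left(-h^{-c}\right).$$
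At every temperature below the roughening point we prove that $\tf(\beta,h)=h^{2+o(1)}$. The critical exponent of the disordered model therefore jumps from two to infinity exactly at the roughening transition. The main tool is a Harnack inequality for vertical shifts, valid for arbitrary measures up to an error proportional to their specific relative entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Real materials contain impurities, and one would like to know which features of a phase transition survive them. The criterion of Harris \cite{Har} predicts when weak disorder alters a critical behavior. It is silent about the behavior which takes its place, and there are few models for which the latter has been described rigorously.

Pinning models supply some of these examples. An interface is attracted or repelled by a flat substrate, with a strength that varies at random from site to site, and it becomes localized when the mean attraction passes a threshold. The one dimensional theory is surveyed in \cite{Gia}. The study of higher dimensional interfaces began with \cite{CM}, and the effect of disorder on the order of the transition has since been determined in three cases.
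\begin{itemize}
\item For the Gaussian free field on $\Z^d$, $d\ge3$, the free energy is quadratic near criticality \cite{GL1,GL2}.
\item The same is true for the Solid-On-Solid surface on $\Z^2$ at sufficiently low temperature \cite{Lac2} (see \cite{Choi} for the related wetting problem).
\item For the Gaussian free field on $\Z^2$, the free energy vanishes faster than every power \cite{Lac1}.
\end{itemize}

The proof of the last result splits the field into independent Gaussian layers and draws on the fine theory of its extrema. It leaves open whether the infinite order is a property of one solvable field or of a whole phase. The question is sharpest for integer valued interfaces, which are flat at low temperature and rough at high temperature. The two regimes are separated by a transition of Berezinskii--Kosterlitz--Thouless type \cite{FS}, near which the usual expansions are not available.

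In this paper we answer the question for two standard families of planar interfaces. For all uniformly convex gradient fields, the quenched free energy has an essential singularity of stretched exponential type. For the integer valued Gaussian field we treat all temperatures: the same singularity is present throughout the rough phase, the roughening point included, and the critical exponent is two throughout the flat phase. Without disorder the exponent is one in both phases.

\section{Model and results}

The heights take values in a set $S$ and interact through a potential $V$. We consider two cases.
\begin{itemize}
\item[(R)] $S=\R$, and $V\in C^2(\R)$ is even, with $V(0)=0$ and $0<c_-\le V''\le c_+<\infty$.
\item[(Z)] $S=\Z$ and $V(t)=Jt^2/2$ for some $J>0$. We then set $c_\pm:=J$.
\end{itemize}
For a square box $\Lambda\subset\Z^2$, let $\partial\Lambda$ be its internal boundary and $\mathring\Lambda:=\Lambda\setminus\partial\Lambda$. Given $\hat\phi\in S^{\partial\Lambda}$, the interface is equal to $\hat\phi$ on $\partial\Lambda$ and has law
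\begin{equation}
\bP^{\hat\phi}_\Lambda(\mathrm d\phi):=\frac1{\cZ^{\hat\phi}_\Lambda}\exp\Big(-\sum_{xy}V(\phi_x-\phi_y)\Big)\prod_{x\in\mathring\Lambda}\mathrm d\phi_x .
\end{equation}
The sum runs over the edges of $\Lambda$, and $\mathrm d\phi_x$ is the Lebesgue or the counting measure. We omit $\hat\phi$ when it vanishes, and we write $\bP_n$ for the box $\Lambda_n:=\{0,\dots,n\}^2$.

The environment $(\omega_x)_{x\in\Z^2}$ is IID, centered and non-degenerate, with law $\bbP$. We fix $\beta>0$ and assume that, for some $\beta_0>0$,
\begin{equation}\label{moments}
\lambda(s):=\log\bbE[e^{s\omega_0}]<\infty\qquad\text{for } s\in[-\beta_0,2\beta].
\end{equation}
A site $x$ is a \emph{contact} if $\delta_x:=\ind_{\{|\phi_x|<1\}}$ equals one. For $h\in\R$, the pinning measure and its partition function are defined by
\begin{equation}
\frac{\mathrm d\bP^{\beta,\omega}_{n,h}}{\mathrm d\bP_n}(\phi):=\frac1{Z^{\beta,\omega}_{n,h}}\exp\Big(\sum_{x\in\mathring\Lambda_n}(\beta\omega_x-\lambda(\beta)+h)\delta_x\Big).
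\end{equation}

\subsection{The free energy and the pure model}

The quenched free energy is
\begin{equation}\label{freen}
\tf(\beta,h):=\limsup_{n\to\infty}\frac1{n^2}\bbE\log Z^{\beta,\omega}_{n,h}.
\end{equation}
For the Gaussian free field the sequence is known to converge \cite{CM}. We shall not need convergence. Jensen's inequality gives the annealed bound $\tf(\beta,h)\le\tf(0,h)\le\max(h,0)$. The following simple facts are checked in Section \ref{sec:chess}.

\begin{proposition}\label{pure}
In cases {\rm(R)} and {\rm(Z)} we have $\tf(\beta,h)=0$ for $h\le0$, and $\tf(0,h)=h^{1+o(1)}$ as $h\to0+$.
\end{proposition}

\subsection{Rough and flat interfaces}

Let $B_r:=\{-r,\dots,r\}^2$. The interface is \emph{flat} if $\sup_R\bE_{B_R}[\phi_0^2]<\infty$ and \emph{rough} otherwise. In case (R) it is always rough. In case (Z) there is $J_c\in(0,\infty)$ such that it is rough if and only if $J\le J_c$, see \cite{FS,AHPS,Lam}. All we use about the two phases is the following dichotomy. Our convention is $\sign(0)=0$.

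\begin{known}[Lammers \cite{Lam}]\label{lammers}
Consider case {\rm(Z)}.
\begin{itemize}
\item[(i)] If the interface is flat, there are $c,C>0$ such that for all $x,y$,
$$\lim_{R\to\infty}\bE_{B_R}[\sign(\phi_x)\sign(\phi_y)]\le Ce^{-c|x-y|}.$$
\item[(ii)] If it is rough, there is $c>0$ such that the average $\bar\phi_r$ of $\phi$ on $\partial B_r$ satisfies
$$\bE_{B_R}[\bar\phi_r^{\,2}]\ge c\log\frac R{r+1}\qquad\text{whenever } R\ge\max\big(8000,\,8(r+1)\big).$$
\end{itemize}
\end{known}

\subsection{The main result}

To our knowledge, the order of the disordered transition has been studied for only one rough planar interface.

\begin{known}[Lacoin \cite{Lac1}]\label{lacoin}
If $S=\R$ and $V(t)=t^2/2$, then for all small $h>0$
$$\exp(-h^{-20})\le\tf(\beta,h)\le\exp(-|\log h|^{3/2}).$$
\end{known}

We prove the following.

\begin{theorem}\label{main}
Consider case {\rm(R)} or {\rm(Z)}, and any $\beta>0$ satisfying \eqref{moments}.
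\begin{itemize}
\item[(i)] If the interface is rough, there are $c=c(V)>0$ and $C<\infty$ such that for all small $h>0$
\begin{equation}\label{roughbounds}
\exp\Big(-C\,\frac{|\log h|}h\Big)\le\tf(\beta,h)\le\exp\big(-h^{-c}\big).
\end{equation}
\item[(ii)] If the interface is flat, then $h^{2+o(1)}\le\tf(\beta,h)\le Ch^2$ as $h\to0+$.
\end{itemize}
In particular the critical point is $h=0$ in all cases, and in case {\rm(Z)}
\begin{equation}
\lim_{h\to0+}\frac{\log\tf(\beta,h)}{\log h}=\begin{cases}\infty&\text{if }J\le J_c,\\ 2&\text{if }J>J_c.\end{cases}
\end{equation}
\end{theorem}

\begin{rem}
For the Gaussian free field, \eqref{roughbounds} improves both bounds of Theorem \ref{lacoin}. The behavior predicted for that field in \cite{Lac1} is $\exp(-h^{-1+o(1)})$. Our lower bound has this form for all the rough models considered here. Our upper bound does not reach it: we prove that $c$ is positive and does not depend on the disorder, but not that it can be taken close to one.
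\end{rem}

\subsection{Organization of the paper}

Section \ref{sec:tools} collects known inequalities and an entropy lemma. Section \ref{sec:harnack} contains the main new tool, Proposition \ref{harnack}. It says that, for a rough interface, raising a local event by one unit changes its frequency by at most a constant factor, however rare the event, unless a comparable amount of entropy is spent.

The upper bounds are proved in Section \ref{sec:upper}. We keep from \cite{Lac1} the idea that a dense cluster of contacts is revealed by an atypical local average of $\omega$. That idea comes in turn from the change of measure method of \cite{GLT}. The Harnack inequality replaces the Gaussian analysis of such clusters.

The lower bound for rough interfaces is proved in Section \ref{sec:rough}, where we combine the Harnack inequality with the chessboard estimate. The lower bound for flat interfaces is proved in Section \ref{sec:flat}. One estimate which follows from Nash's regularity theory is left to Appendix \ref{app}.

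\section{A toolbox}\label{sec:tools}

\subsection{Notation and conventions}

The letters $c$ and $C$ stand for positive constants which may change from line to line. They depend only on $V$ in statements which do not involve $\omega$, and otherwise also on $\beta$ and on the law of $\omega_0$. We use the sup norm on $\Z^2$, and set
$$B_r(x):=x+B_r,\qquad \cE(v):=\sum_{xy}(v_x-v_y)^2,\qquad \chi:=\lambda(2\beta)-2\lambda(\beta).$$
The translate by $x\in\Z^2$ of a local function $f$ is $\tau_xf$, and its \emph{vertical shift} is $\theta f(\phi):=f(\phi+1)$. If $f$ depends on the heights in $B_r$, we let $P_rf(\hat\phi):=\bE^{\hat\phi}_{B_r}[f]$. This is a function of the heights on $\partial B_r$, and $P_r$ commutes with $\theta$.

\subsection{Two Gaussian bounds}

We have $V(a+b)+V(a-b)\le2V(a)+c_+b^2$. By the Cauchy--Schwarz inequality, for $f\ge0$ and any $S$-valued $v$ vanishing on $\partial\Lambda$,
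\begin{equation}\label{shift}
\bE^{\hat\phi}_\Lambda[f(\phi+v)]\;\bE^{\hat\phi}_\Lambda[f(\phi-v)]\ge e^{-c_+\cE(v)}\,\bE^{\hat\phi}_\Lambda[f]^2 .
\end{equation}
This two-sided shift is the one used in Pfister's proof of the Mermin--Wagner theorem \cite{Pf}.

In the other direction, Gaussian domination states that for a linear form $\ell$,
\begin{equation}\label{domin}
\bE\big[e^{\ell(\phi)-\bE\ell(\phi)}\big]\le\exp\Big(\frac1{2c_-}\sup_v\frac{\ell(v)^2}{\cE(v)}\Big),
\end{equation}
where $v$ runs over the real span of the differences of admissible configurations. In case (R) this is the Brascamp--Lieb inequality \cite{BL}. It holds for every boundary condition, also after adding a linear term to the Hamiltonian. In case (Z) it holds whenever the admissible configurations form a lattice, by completing the square and using the first inequality in \eqref{RSD} below.

For $x,y\in B_r$ and $r\ge2$, the quantity $(v_x-v_y)^2$ is at most $C\log r$ times the energy of $v$ in $B_r$. Consider $m$ translates of $B_r$ such that no edge is in more than two of them, and let $x_i,y_i$ lie in the $i$-th one. With zero or periodic boundary condition, \eqref{domin} and a union bound over signs give
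\begin{equation}\label{pairs}
\bP\big(|\phi_{x_i}-\phi_{y_i}|\ge t\text{ for all }i\le m\big)\le\big(2e^{-ct^2/\log r}\big)^m .
\end{equation}

\subsection{Correlation inequalities for integer heights}\label{sec:corr}

This subsection concerns case (Z). For a lattice $\cL$, of any rank, in a Euclidean space, set
$$\mathsf f_\cL(x):=\sum_{z\in\cL}e^{-J\|z+x\|^2/2}\Big/\sum_{z\in\cL}e^{-J\|z\|^2/2}.$$
For all vectors $x,y$ and every sublattice $\cL'\subset\cL$ we have
\begin{equation}\label{RSD}
\mathsf f_\cL\le1,\qquad \mathsf f_\cL(x+y)\,\mathsf f_\cL(x-y)\ge\mathsf f_\cL(x)^2\,\mathsf f_\cL(y)^2,\qquad\mathsf f_{\cL'}\le\mathsf f_\cL .
\end{equation}
The first inequality follows from Poisson summation. It implies that, with zero boundary condition, zero is the most likely value of each height. The other two are due to Regev and Stephens-Davidowitz \cite{RSD}. They were applied to height functions in \cite{AHPS}.

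As in \cite{Lupu}, we extend $\phi$ to the edges by independent Brownian bridges of duration $1/J$. A \emph{domain} is a bounded open subset $D$ of the union of the edges, with finite boundary. We let $\bP_D$ be the law of the extended field which vanishes outside $D$ and is an integer at every vertex. A \emph{sign cluster} is a connected component of $\{\phi\ne0\}$. Given $|\phi|$, the clusters have independent uniform signs.

The field has the strong Markov property, which we use in two ways. First, once the clusters of some given vertices have been revealed, the rest of the field has law $\bP_{D'}$ in the remaining domain $D'$. Second, for an integer $s\ge1$, remove from $D$ the closure of the set of points joined to $D^c$ by a path along which $\phi<s$ (a first passage set, in the language of \cite{ALS}), and call $D_s$ what is left. Then $\phi\le s$ outside $D_s$. Given $D_s$, the restriction of $\phi-s$ to $D_s$ has law $\bP_{D_s}$, and $D_{s+1}$ is obtained from it as $D_1$ is obtained from $\phi$.

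When $D$ is the interior of a box, each vertex outside $D_s$ is joined to infinity by a lattice path which avoids $D_s$. If $B_r(x)$ contains such a vertex, the random walk has a probability bounded below of hitting this path each time it crosses $B_{4r}(x)\setminus B_{2r}(x)$. Hence the Green function of $D_s$ satisfies
\begin{equation}\label{green}
G_{D_s}(x,y)\le C+C\log_+\frac r{1+|x-y|}\qquad\text{for all $y$, if } B_r(x)\not\subset D_s .
\end{equation}

Finally, $|\phi|$ satisfies the FKG lattice condition (see \cite{LO} for a more general result). Indeed, on a finite set of points containing the vertices, its density is a product of one-site factors and of an Ising partition function with couplings proportional to $|\phi_x||\phi_y|$. It is log-supermodular by Griffiths' inequalities, and so are its marginals \cite{KR}. We use three consequences.
\begin{itemize}
\item[(M1)] Under $\bP_D$, increasing functions of $|\phi|$ are positively correlated.
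\item[(M2)] The law of $|\phi|$ under $\bP_D$ is stochastically increasing in $D$.
\item[(M3)] For an integer $s\ge1$, a set of vertices $A$ and $x\notin A$, the ratio of the conditional probabilities of $\{|\phi_x|=s\}$ and of $\{\phi_x=0\}$ given $(|\phi_y|)_{y\in A}$ is a nondecreasing function of $(|\phi_y|)_{y\in A}$.
\end{itemize}

\subsection{States and their entropy}

We use three reference measures $\bR_n$. The first is $\bP_n$. The second is the periodic measure $\bP^{\rm per}_n$, for which opposite sides of $\Lambda_n$ are glued and $\phi_0$ is restricted to $[0,1)$. The third is the \emph{planted} measure
\begin{equation}
\tilde\bP_n(\mathrm d\phi,\mathrm d\omega):=\exp\Big(\sum_{x\in\mathring\Lambda_n}(\beta\omega_x-\lambda(\beta))\delta_x\Big)\bP_n(\mathrm d\phi)\,\bbP(\mathrm d\omega).
\end{equation}
Under $\tilde\bP_n$ the field has law $\bP_n$. Given $\phi$, the $\omega_x$ are independent, with a tilted law at the contacts.

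Let $\nu_n$ be probability measures whose relative entropy satisfies $H(\nu_n|\bR_n)\le(\gep+o(1))n^2$ along a sequence of values of $n$. Fix a free ultrafilter on this sequence, write $\mathrm{Lim}$ for the associated limit, and for bounded local $f$ set
\begin{equation}
\av f:=\mathrm{Lim}\ \frac1{n^2}\sum_x\nu_n(\tau_xf).
\end{equation}
The sum is over the $x$ for which $\tau_xf$ depends only on sites of $\mathring\Lambda_n$. We call this positive linear functional a \emph{state with entropy $\gep$}. The ultrafilter only spares us questions of tightness.

\begin{lemma}\label{entropy}
Consider a state with entropy $\gep$, and bounded functions $f,f',g$ of the variables in $B_r$.
\begin{itemize}
\item[(i)] If $\bR_n[\exp\sum_{x\in X}\tau_xg]\le1$ whenever the boxes $B_r(x)\subset\mathring\Lambda_n$, $x\in X$, are disjoint, then $\av g\le|B_r|\gep$.
\item[(ii)] If $f\ge0$ depends only on $\phi$, then for $\eta\in(0,1]$
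$$\big|\av f-\av{P_rf}\big|\le\eta\av{P_rf}+\eta^{-1}\|f\|_\infty|B_r|\gep .$$
\item[(iii)] Let $0\le f,f'\le1$. For each $x$, let $\cF_x$ be a $\sigma$-field for which $\tau_yf$ and $\tau_yf'$ are measurable whenever $B_r(y)\cap B_r(x)=\emptyset$. If $\bR_n[\tau_xf\,|\,\cF_x]\le\bR_n[\tau_xf'\,|\,\cF_x]$ whenever $B_r(x)\subset\mathring\Lambda_n$, then
$$\av f\le4\av{f'}+8|B_r|\gep .$$
\end{itemize}
\end{lemma}

\begin{proof}
The entropy inequality gives $\nu_n(\sum_{x\in X}\tau_xg)\le H(\nu_n|\bR_n)$. Summing over the $|B_r|$ classes modulo $(2r+1)\Z^2$ proves (i). For the other two points we use $e^u\le1+u+u^2$ for $|u|\le1$. For (ii), assume $f\le1$ and let $g:=\pm\eta(f-P_rf)-\eta^2P_rf$. Then $P_re^g\le1$, and (i) applies by the Markov property. For (iii), let $g:=f/8-f'/2$. Then $e^g\le1+(f-f')/4$, so that $\bR_n[e^{\tau_xg}|\cF_x]\le1$. The assumption of (i) follows by removing the boxes one at a time.
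\end{proof}

\section{A Harnack inequality for rough interfaces}\label{sec:harnack}

Vertical shifts have long been used to compare partition functions in wetting problems, see for instance \cite{CV}. The following statement is a local version, with a constant that depends neither on the measure nor on the event.

\begin{proposition}\label{harnack}
If the interface is rough, there is $\Gamma\ge2$ such that for every state with entropy $\gep$, every $r\ge1$, every $f:S^{B_r}\to[0,1]$ and every $t\in\Z$,
\begin{equation}\label{eq:harnack}
\av{\theta^tf}\le\Gamma^{|t|}\big(\av f+r^4\gep\big).
\end{equation}
\end{proposition}

Roughness enters the proof through one estimate, whose important feature is its uniformity in the boundary condition.

\begin{lemma}\label{MW}
If the interface is rough, there are $\kappa$ and $r_0$ with the following property. For $r\ge r_0$, $R\ge r^2$, any bounded $f:S^{B_r}\to\R_+$ and any $\hat\phi$, the sequence $u(t):=P_R\theta^tf(\hat\phi)$ satisfies
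\begin{equation}\label{eq:MW}
u(t+1)\,u(t-1)\ge e^{-\kappa/\log R}\,u(t)^2,\qquad t\in\Z .
\end{equation}
\end{lemma}

\subsection{Proof of Proposition \ref{harnack}}

Lemma \ref{MW} controls the shift of an event whose conditional probability in $B_R$ is at least a negative power of $R$. Lemma \ref{entropy}(ii) allows us to pass to a larger box when the conditional probability is smaller than that. We alternate between the two.

Let $0\le f\le1$ in Lemma \ref{MW} and suppose that $u(1)\ge R^{-10}$. Then $u$ is positive, and for $j\ge1$
$$0\ge\log u(1+j)\ge\log u(1)+j\log\frac{u(1)}{u(0)}-\frac{\kappa\,j(j+1)}{2\log R}.$$
Taking $j=\lceil\log R\rceil$ bounds $u(1)/u(0)$ by a constant $C_1\ge1$. We thus have the pointwise bound
\begin{equation}\label{onestep}
\theta P_Rf\le\max\big(C_1P_Rf,\ R^{-10}\big).
\end{equation}

Set $R_0:=\max(r,r_0,2)$, $M_0:=1$ and $f_0:=f$. For $k\ge1$ define $R_k:=R_{k-1}^2$, $M_k:=R_k^{-5}$, $\eta_k:=2^{-k-2}$ and
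$$g_k:=P_{R_k}f_{k-1},\qquad f_k:=\frac{M_k\,g_k}{M_k+g_k},\qquad s_k:=\frac{g_k^2}{M_k+g_k}.$$
Then $g_k=f_k+s_k$, and $f_k\le M_k$ depends only on the heights in $B_{R_k}$. Where $\theta g_k\le C_1g_k$ we have $\theta s_k\le C_1^2s_k$. Elsewhere $\theta g_k\le R_k^{-10}$ by \eqref{onestep}, so that $\theta s_k\le R_k^{-5}\theta g_k\le\eta_k\theta g_k$. In both cases
$$(1-\eta_k)\,\theta g_k\le\theta f_k+C_1^2s_k .$$
Apply Lemma \ref{entropy}(ii) in $B_{R_k}$ to $\theta f_{k-1}$ and to $f_{k-1}$. With $e_k:=\eta_k^{-1}M_{k-1}|B_{R_k}|\gep$, we obtain
\begin{align}
\av{\theta f_{k-1}}&\le\frac{1+\eta_k}{1-\eta_k}\big(\av{\theta f_k}+C_1^2\av{s_k}\big)+e_k,\label{rec1}\\
(1-\eta_k)\big(\av{f_k}+\av{s_k}\big)&\le\av{f_{k-1}}+e_k .\label{rec2}
\end{align}
We have $\prod_k\frac{1+\eta_k}{1-\eta_k}\le2$, $\sum_ke_k\le Cr^4\gep$ and $\av{\theta f_k}\le M_k\to0$. Iterating \eqref{rec1} and \eqref{rec2} gives, respectively,
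$$\av{\theta f}\le2C_1^2\sum_k\av{s_k}+Cr^4\gep,\qquad \sum_k\av{s_k}\le2\av f+Cr^4\gep .$$
Hence $\av{\theta f}+r^4\gep\le\Gamma(\av f+r^4\gep)$ for a constant $\Gamma$. The same proof applies to $\theta^{-1}$, and \eqref{eq:harnack} follows by induction on $|t|$.\qed

\subsection{Proof of Lemma \ref{MW}}

In case (R), apply \eqref{shift} with a function $v$ equal to one on $B_r$ and to zero on $\partial B_R$, such that $\cE(v)\le C/\log(R/r)\le2C/\log R$.

In case (Z), let $\cL$ be the lattice of the gradients of the integer functions on $B_R$ which vanish on $B_r\cup\partial B_R$, and let $y:=\nabla\ind_{B_r}$. Extend each $\xi\in\Z^{B_r}$ by $\hat\phi$ on $\partial B_R$ and by zero elsewhere. Up to a factor independent of $t$, we have $u(t)=\sum_\xi f(\xi)\,\mathsf f_\cL(\nabla\xi-ty)$. By \eqref{RSD} and Cauchy--Schwarz,
$$u(t+1)u(t-1)\ge\mathsf q(r,R)^2u(t)^2,\quad\text{where}\quad \mathsf q(r,R):=\mathsf f_\cL(y)=\frac{\bP_{B_R}(\phi\equiv1\text{ on }B_r)}{\bP_{B_R}(\phi\equiv0\text{ on }B_r)}.$$
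It remains to prove that $\mathsf q(r,R)\ge1-C/\log R$.

\medskip\noindent\emph{Step 1: there are an integer $K$ and $c>0$ such that $\mathsf q(r,Kr)\ge c$ for all $r\ge1$.}
We work under $\bP:=\bP_{B_{Kr}}$, with $K\ge8000$, and set $p:=\bP(B_r\subset D_1)$. By the Markov property and (M2),
$$\bP(\phi\equiv1\text{ on }B_r)\ge\bE\big[\ind_{\{B_r\subset D_1\}}\bP_{D_1}(\phi\equiv0\text{ on }B_r)\big]\ge p\,\bP(\phi\equiv0\text{ on }B_r),$$
so that $\mathsf q(r,Kr)\ge p$. Given $D_1$, the average $\bar\phi_r$ is at most one plus the average of a field with law $\bP_{D_1}$. If $B_r\not\subset D_1$, the latter has variance at most $C$, by \eqref{domin} and by \eqref{green} with radius $2r$. Moreover $\bE[\bar\phi_r^{\,4}]\le C(\log K)^2$ by \eqref{domin}. Theorem \ref{lammers}(ii), symmetry and Cauchy--Schwarz now give
$$c\log(K/2)\le\bE\big[(\bar\phi_r)_+^2\big]\le C+C\sqrt p\,\log K,$$
with constants independent of $r$ and $K$. For $K$ large this bounds $p$ from below.

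\medskip\noindent\emph{Step 2: annuli in series.}
Let $m:=\lfloor\log_K(R/r)\rfloor$, which is at least $c\log R$ if $r_0$ is large. Let $\cL'\subset\cL$ correspond to the functions which are constant on each $\partial B_{K^jr}$, $j\le m$, and vanish outside $\mathring B_{K^mr}$. The weights then factorize over the $m$ annuli, and by \eqref{RSD}
$$\mathsf q(r,R)\ge\mathsf f_{\cL'}(y)=\frac{P(U=1)}{P(U=0)},\qquad U:=U_1+\dots+U_m .$$
Here the $U_j$ are independent and symmetric: $U_j$ is the height difference across the $j$-th annulus when the field is constant on each of its two boundaries.

By \eqref{domin} each $U_j$ has variance at most $C$, and by \eqref{RSD} zero is the most likely value of $U_j$ and of $U$. Hence $P(U_j=0)\ge c$ and $P(U=0)\ge cm^{-1/2}$. Step 1 gives $P(U_j=1)\ge c$, and therefore $|E[e^{isU_j}]|\le e^{-cs^2}$ for $|s|\le\pi$. By Fourier inversion,
$$P(U=0)-P(U=1)\le\frac1{2\pi}\int_{-\pi}^\pi(1-\cos s)\,e^{-cms^2}\,\mathrm ds\le Cm^{-3/2}.$$
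Thus $\mathsf q(r,R)\ge1-C/m$.\qed

\section{The upper bounds on the free energy}\label{sec:upper}

The argument has three parts. The pinning measure differs from the planted measure by an entropy of at most $h$ per contact. For a rough interface, so small an entropy cannot prevent a polynomial fraction of the contacts from producing dense clusters. Finally, each dense cluster leaves a mark in the planted environment which is extremely rare in the true one.

\subsection{The entropy of the pinning measure}

Fix $h>0$ and let $\nu_n(\mathrm d\phi,\mathrm d\omega):=\bP^{\beta,\omega}_{n,h}(\mathrm d\phi)\bbP(\mathrm d\omega)$. Its density with respect to $\tilde\bP_n$ is $e^{h\sum_x\delta_x}/Z^{\beta,\omega}_{n,h}$, so that
$$H(\nu_n|\tilde\bP_n)=h\,\nu_n\Big(\sum_x\delta_x\Big)-\bbE\log Z^{\beta,\omega}_{n,h}.$$
Take a subsequence which realizes \eqref{freen} and along which the mean contact fraction converges to some $\rho$. We obtain a state with $\av{\delta_0}=\rho$ and with entropy
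\begin{equation}\label{identity}
\gep=h\rho-\tf(\beta,h).
\end{equation}
We may assume that $\tf(\beta,h)>0$. Then both $\gep$ and $\tf(\beta,h)$ are at most $h\rho$.

Set $\sigma_x:=\ind_{\{\omega_x>0\}}-\bbP(\omega_0>0)$ and $\gamma:=\bbE[\sigma_0e^{\beta\omega_0-\lambda(\beta)}]>0$. Under $\nu_n$ the $\sigma_x$ are IID and centered. Under $\tilde\bP_n$, given $\phi$, they are independent with means $\gamma\delta_x$. By Hoeffding's lemma, Lemma \ref{entropy}(i) applies with $r=0$ to $g:=\eta(\gamma\delta_0-\sigma_0)-\eta^2$. For $\eta=\gamma\rho/2$ it gives $\gep\ge\gamma^2\rho^2/4$. By \eqref{identity},
\begin{equation}
\tf(\beta,h)\le h\rho-\gamma^2\rho^2/4\le h^2/\gamma^2 .
\end{equation}
This version of the smoothing inequality \cite{GT,GL1} is the upper bound in Theorem \ref{main}(ii).

\subsection{Contacts come in clusters}

Let $\cC_r:=\{\sum_{x\in B_r}\delta_x\ge r^{7/4}\}$.

\begin{proposition}\label{cluster}
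If the interface is rough, then for all large $r$ and every state with entropy $\gep$ relative to $\bP_n$ or $\tilde\bP_n$,
$$\av{\delta_0}\le r^C\big(\av{\ind_{\cC_r}}+\gep+e^{-r}\big).$$
\end{proposition}

\begin{proof}[Proof of the upper bound in \eqref{roughbounds}]
Let $\cW_r:=\{\sum_{x\in B_r}\sigma_x\ge r^{5/3}\}$. For large $r$, Hoeffding's inequality gives $\av{\ind_{\cW_r}}=\bbP(\cW_r)\le e^{-r}$. Under the planted measure, given a field in $\cC_r$, the event $\cW_r$ has probability at least $1/2$ by Chebyshev's inequality. We apply Lemma \ref{entropy}(iii) with $f=\frac12\ind_{\cC_r}$, $f'=\ind_{\cW_r}$, and $\cF_x$ generated by $\phi$ and the environment outside $B_r(x)$. This yields
$$\av{\ind_{\cC_r}}\le8e^{-r}+16|B_r|\gep .$$
By Proposition \ref{cluster} and $\gep\le h\rho$, there is $b=b(V)$ such that $\rho\le r^b(h\rho+e^{-r})$ for all large $r$. For $r:=\lfloor(2h)^{-1/b}\rfloor$ we obtain $\rho\le2r^be^{-r}$, and hence
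$$\tf(\beta,h)\le h\rho\le e^{-r}\le\exp(-h^{-1/(2b)})$$
when $h$ is small.
\end{proof}

To prove Proposition \ref{cluster} we need to know that the heights near a typical contact are only logarithmically large.

\begin{lemma}\label{regular}
In the setting of Proposition \ref{cluster} there is $A=A(V)$ such that for all large $r$ and all $y\in B_r$, with $T:=\lceil A\log r\rceil$,
$$\av{\delta_0\ind_{\{|\phi_y|\ge T\}}}\le\tfrac14\av{\delta_0}+r^C\gep+e^{-r}.$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{cluster}]
Suppose that $|\phi_y|<T$ at more than half of the sites of $B_r$. Then for some integer $|t|\le T$, at least $|B_r|/(4T+2)\ge r^{7/4}$ of them satisfy $|\phi_y+t|<1$. Hence
$$\delta_0\le\frac2{|B_r|}\sum_{y\in B_r}\delta_0\ind_{\{|\phi_y|\ge T\}}+\sum_{|t|\le T}\theta^t\ind_{\cC_r}.$$
We average this inequality, using Lemma \ref{regular} for the first sum and Proposition \ref{harnack} for the second. Since $(2T+1)\Gamma^T\le r^C$, the result follows.
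\end{proof}

\subsection{Proof of Lemma \ref{regular} for integer heights}

We may assume $y\ne0$. Let $R:=r^K$, with an integer $K\ge2$ to be chosen, and set
$$\alpha:=\frac{\bP_{B_R}(\phi_0=0,\ |\phi_y|=T)}{\bP_{B_R}(|\phi_0|\le2T,\ |\phi_y|=T)} .$$
Let $\cF_x$ be generated by $|\phi|$ outside $\mathring B_R(x)$. Condition on $\cF_x$ and on $|\phi_{x+y}|$, and suppose that $|\phi_{x+y}|\ge T$. By (M3), the ratio of the probabilities of $\{\phi_x=0\}$ and of $\{|\phi_x|\le2T\}$ is largest when $|\phi_{x+y}|=T$ and the field vanishes outside $\mathring B_R(x)$. It is then equal to $\alpha$. So Lemma \ref{entropy}(iii) applies in $B_R$ to $f=\delta_0\ind_{\{|\phi_y|\ge T\}}$ and $f'=\alpha\ind_{\{|\phi_0|\le2T\}}$. With Proposition \ref{harnack} we get
\begin{equation}\label{regZ}
\av f\le4\alpha(4T+1)\Gamma^{2T}\big(\av{\delta_0}+\gep\big)+8|B_R|\gep .
\end{equation}

To estimate $\alpha$, let $u(t):=\bP_{B_R}(\phi_y=t)$ and $w:=\bP_{B_R}(|\phi_y-\phi_0|\ge T)$. The numerator of $\alpha$ is at most $w$, and its denominator is at least $u(T)-w$. By \eqref{pairs}, $w\le2e^{-c_1T^2/\log r}$ for some $c_1>0$. The sequence $\log u(t)+\kappa t^2/(2\log R)$ is even, and it is convex by Lemma \ref{MW}. Since $u$ is maximal at zero and $\bE_{B_R}[\phi_y^2]\le C\log R$, this gives
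$$u(T)\ge u(0)\,e^{-\kappa T^2/(2\log R)}\ge c(\log R)^{-1/2}e^{-\kappa T^2/(2K\log r)}.$$
Choose $K\ge\kappa/c_1$ and $A:=9(\log\Gamma)/c_1$. For large $r$ we obtain $\alpha\le e^{-c_1T^2/(3\log r)}\le\Gamma^{-3T}$, and \eqref{regZ} proves the lemma.\qed

\subsection{Proof of Lemma \ref{regular} for real heights}

For a general convex potential we do not have (M3). We use instead the following estimate, proved in Appendix \ref{app}.

\begin{lemma}\label{nash}
In case {\rm(R)} there is an integer $K\ge2$ with the following property. Let $r\ge2$ and $R:=r^K$, and let $\hat\phi$ have oscillation at most $r$ on $\partial B_R$. For $a\in\R$, let $\mu_a$ be the probability measure proportional to $e^{a\phi_0}\bP^{\hat\phi}_{B_R}$. Then $|\mu_a(\phi_y-\phi_0)|\le C(1+|a|)\log r$ for all $y\in B_r$.
\end{lemma}

Let $\cB$ be the event that the oscillation of $\phi$ on $\partial B_R$ exceeds $r$. By \eqref{pairs}, it occurs in $m$ given disjoint boxes with probability at most $w^m$, where $w:=2|B_R|^2e^{-cr^2/\log R}$. Expanding the product of the $1+\tau_x\ind_\cB$, we see that Lemma \ref{entropy}(i) applies to $g=(\log2)\ind_\cB-w$. For large $r$,
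\begin{equation}\label{wild}
\av{\ind_\cB}\le e^{-r}+2|B_R|\gep .
\end{equation}
Let $\eta:=1/(16(2\Gamma+1))$. We claim that if $A$ is large enough, then for all large $r$ and every boundary condition outside $\cB$,
\begin{equation}\label{regR}
\mu_0\big(|\phi_0|<1,\ |\phi_y|\ge T\big)\le\eta\,\mu_0(|\phi_0|<2).
\end{equation}
Given \eqref{regR}, we apply Lemma \ref{entropy}(iii), with $\cF_x$ generated by $\phi$ outside $\mathring B_R(x)$, and then Proposition \ref{harnack}. This gives
$$\av{\delta_0\ind_{\{|\phi_y|\ge T\}}\ind_{\cB^c}}\le4\eta\av{\theta^{-1}\delta_0+\delta_0+\theta\delta_0}+8|B_R|\gep\le\tfrac14\av{\delta_0}+9|B_R|\gep,$$
which together with \eqref{wild} proves the lemma.

To prove \eqref{regR}, let $q$ be the density of $\phi_0$ under $\mu_0$. It is log-concave by Pr\'ekopa's theorem. On the other hand $q(s)e^{2c_+s^2}$ is an integral of log-convex functions of $s$, hence log-convex. So $(\log q)'$ exists and is $4c_+$-Lipschitz. Set $a:=-(\log q)'(0)$ and $a_0:=8c_++\log(1/\eta)$.

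If $|a|\ge a_0$, then on $[-2,2]$ the function $(\log q)'$ has a constant sign and modulus at least $\log(1/\eta)$. Translating $(-1,1)$ by one unit gives $\mu_0(|\phi_0|<1)\le\eta\mu_0(|\phi_0|<2)$.

If $|a|<a_0$, we use $\mu_a$. Under this measure the density of $\phi_0$ is maximal at zero, and its variance is at most $C\log R$ by \eqref{domin}. The maximum is therefore at least $c(\log R)^{-1/2}$, and the Lipschitz bound gives $\mu_a(|\phi_0|<1)\ge c(\log R)^{-1/2}$. By Lemma \ref{nash} and \eqref{domin}, we have $\mu_a(|\phi_y-\phi_0|\ge T-1)\le1/r$ if $A$ is large. Hence, for large $r$,
$$\mu_0\big(|\phi_y|\ge T\,\big|\,|\phi_0|<1\big)\le e^{2a_0}\mu_a\big(|\phi_y|\ge T\,\big|\,|\phi_0|<1\big)\le Ce^{2a_0}\frac{\sqrt{\log R}}r\le\eta .$$
This proves \eqref{regR}.\qed

\section{The lower bound for rough interfaces}\label{sec:rough}

We force the interface to have of order $\log N$ contacts in each block of size $N$, at a cost of order $\log\log N$ per block. The contacts are so few, and their positions so uncertain, that the disorder averages out. The reward $h\log N$ exceeds the cost once $\log N$ is a large multiple of $|\log h|/h$.

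\subsection{The chessboard estimate}\label{sec:chess}

Roughness is not used in this subsection. Let $n$ be a multiple of $4N$. We cover the torus $(\Z/n\Z)^2$ by the $k:=(n/2N)^2$ blocks $B_N(2Nz)$, which overlap along their sides. Let $\mm_n$ be the infinite measure with density $\exp(-\sum_{xy}V(\phi_x-\phi_y))/\cZ_n^{\rm per}$, normalized so that its restriction to $I:=\{\phi_0\in[0,1)\}$ is $\bP^{\rm per}_n$.

For $f:S^{B_N}\to\R_+$, let $\pi_zf$ be the copy of $f$ in the block $z$ obtained by successive reflections in the sides of the blocks. Set $\|f\|:=\mm_n(\prod_z\pi_zf)^{1/k}$. We identify events with their indicators, and write $\cG^*$ for $\prod_z\pi_z\cG$. Any nearest neighbor model is reflection positive through lines of sites. The chessboard estimate and the subadditivity which follows from it \cite{FILS,Bis} give the first two of the relations
\begin{equation}\label{chess}
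\mm_n\Big(\prod_z\pi_zf_z\Big)\le\prod_z\|f_z\|,\qquad\|f+f'\|\le\|f\|+\|f'\|,\qquad\|\theta f\|=\|f\| .
\end{equation}
(One applies them with the heights restricted to $[-M,M]$ and lets $M\to\infty$.) The third relation expresses the invariance of $\mm_n$ under vertical shifts.

\begin{lemma}\label{norms}
Uniformly in $n$, for $N\ge2$, $x\in B_N$ and $t>0$,
$$\|I\|\ge c(\log N)^{-1/2}\qquad\text{and}\qquad\big\|I\cap\{|\phi_x-\phi_0|\ge t\}\big\|\le2e^{-ct^2/\log N}.$$
\end{lemma}

\begin{proof}
The second bound is \eqref{pairs}. For the first, consider the integer vector $(\lfloor\phi_{2Nz}\rfloor)_z$ under $\bP_n^{\rm per}$. It is determined by its increments along a spanning tree of the blocks, and these have second moment at most $C\log N$. Its Shannon entropy is thus at most $k\log(C\sqrt{\log N})$, so one of its values has probability at least $(C\sqrt{\log N})^{-k}$. By \eqref{chess}, the probability of any value is at most $\|I\|^k$.
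\end{proof}

Next we return from the torus to the box. Let $\cG$, which may depend on $n$, be an event contained in $\{\max_{B_N}|\phi|\le M\}$ for a fixed $M$. Then
\begin{equation}\label{transfer}
\tf(\beta,h)\ge\limsup_{n\to\infty}\frac1{n^2}\,\bbE\log\mm_n\Big(\cG^*\,e^{\sum_x(\beta\omega_x-\lambda(\beta)+h)\delta_x}\Big).
\end{equation}
Indeed, view the torus as $\Lambda_n$ with its sides glued. On $\cG^*$, resetting the heights on $\partial\Lambda_n$ to zero changes the energy by at most $O(n)+\beta\sum_{\partial\Lambda_n}|\omega_x|$, and these heights range over a set of measure $e^{O(n)}$. As for the normalizations, for $\hat\phi$ with values in $[0,1)$ the proof of \eqref{shift} gives $\cZ^{\hat\phi}_{\Lambda_n}=(\cZ^{\hat\phi}_{\Lambda_n}\cZ^{-\hat\phi}_{\Lambda_n})^{1/2}\ge e^{-Cn}\cZ_{\Lambda_n}$. Hence $\cZ^{\rm per}_n\ge e^{-Cn}\cZ_{\Lambda_n}$, and \eqref{transfer} follows.

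From now on we use the notation
$$t_1:=\lceil(\log N)^2\rceil,\qquad \cB_1:=\Big\{\max_{B_N}|\phi_x-\phi_0|\ge t_1-1\Big\},\qquad X_t:=\sum_{x\in B_N}\theta^t\delta_x .$$
Thus $X_t$ is the number of contacts in the block after the interface is raised by $t$.

\begin{proof}[Proof of Proposition \ref{pure}]
Only the lower bounds need a proof. For large $N$, Lemma \ref{norms} gives $\|I\cap\cB_1\|\le1/N$ and $\|I\setminus\cB_1\|\ge1/\log N$. Raising $I\setminus\cB_1$ by $t_1$ gives an event without contacts. By \eqref{transfer}, $4N^2\tf(\beta,h)\ge-\log\log N$ for all large $N$, so that $\tf(\beta,h)\ge0$.

On $I\setminus\cB_1$ we also have $X_t\ge|B_N|/(2t_1+1)$ for some $|t|\le t_1$. By subadditivity, one of these $2t_1+1$ events has norm at least $(\log N)^{-4}$. After raising it by $t$, we get $4N^2\tf(0,h)\ge chN^2/t_1-4\log\log N$ for $h>0$. We conclude by taking $N=\lceil1/h\rceil$.
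\end{proof}

\subsection{Prescribing the number of contacts}

We now raise the interface until only about $\log N$ contacts are left. The Harnack inequality prevents the number of contacts from skipping over this range.

\begin{lemma}\label{block}
Assume that the interface is rough. There is $c_2>0$ such that the following holds for every $\zeta>0$, with $L:=\lceil\zeta\log N\rceil$. If $N\ge N_0(\zeta)$ and $n$ is large, there is an event
$$\cG\subset\Big\{L\le X_0\le8\Gamma L,\ \max_{B_N}|\phi|\le2t_1\Big\}$$
such that $\|\cG\|\ge(\log N)^{-3}$ and $\|\delta_x\cG\|\le N^{-c_2}$ for all $x\in B_N$.
\end{lemma}

\begin{proof}
Let $\cJ_t:=\{X_t>4\Gamma(X_{t+1}+L)\}$. We first show that
\begin{equation}\label{jump}
\limsup_{n\to\infty}\|I\cap\cJ_t\|\le e^{-L}.
\end{equation}
Suppose that the norm tends to $e^{-s}>0$ along a subsequence. Conditioning $\bP^{\rm per}_n$ on $(I\cap\cJ_t)^*$ produces a state with entropy $s/(4N^2)$. Each site belongs to between one and four blocks, so summing the inequality which defines $\cJ_t$ over the blocks gives
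$$\av{\theta^t\delta_0}\ge\Gamma\big(\av{\theta^{t+1}\delta_0}+L/(4N^2)\big).$$
Proposition \ref{harnack}, with $r=1$, forces $s\ge L$. This proves \eqref{jump}.

Set $t_0:=\lfloor\log N/(4\log(5\Gamma))\rfloor$. Let $\cB_2$ be the event that $|\phi_x-\phi_0|\ge t_0-1$ at half or more of the sites of $B_N$. Its indicator is at most $2|B_N|^{-1}\sum_x\ind_{\{|\phi_x-\phi_0|\ge t_0-1\}}$, so that $\|I\cap\cB_2\|\le N^{-c}$ by Lemma \ref{norms}. For large $N$ and $n$, it follows that the event
$$I':=I\setminus\Big(\cB_1\cup\cB_2\cup\bigcup_{|t|\le t_1}\cJ_t\Big)$$
has norm at least $c(\log N)^{-1/2}$.

On $I'$ we have $X_{t_1}=0$. Half of the heights lie in $(-t_0,t_0)$, so $X_s\ge N^{3/2}$ for some $|s|\le t_0$. Since $X_t+L\le5\Gamma(X_{t+1}+L)$ for $|t|\le t_1$, we get $X_{t_0}+L\ge N^{3/2}(5\Gamma)^{-2t_0}\ge N$, and in particular $X_{t_0}\ge L$. The last $t\in[t_0,t_1)$ for which $X_t\ge L$ then satisfies $X_t\le8\Gamma L$.

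By subadditivity there is a deterministic $t\in[t_0,t_1)$ such that $I'\cap\{L\le X_t\le8\Gamma L\}$ has norm at least $(\log N)^{-3}$. Let $\cG$ be this event raised by $t$. On $\cG$, a contact $x$ satisfies $|\phi_x-\phi_0|\ge t_0-1$. The bound on $\|\delta_x\cG\|$ therefore follows from Lemma \ref{norms}, with $c_2$ independent of $\zeta$.
\end{proof}

\subsection{Proof of the lower bound in \eqref{roughbounds}}

We combine a second moment bound with concentration, a device which goes back to Frieze \cite{Fri}. Fix $\zeta>0$ with $8\Gamma\chi\zeta\le c_2/2$, take $\cG$ from Lemma \ref{block}, and set
$$Y:=\mm_n\big(\cG^*e^{\sum_x(\beta\omega_x-\lambda(\beta))\delta_x}\big).$$
We have $\bbE Y=\|\cG\|^k$ and $\bbE Y^2=\mm_n^{\otimes2}\big(\cG^*(\phi)\cG^*(\phi')e^{\chi\sum_x\delta_x\delta'_x}\big)$. Fix $\phi'\in\cG^*$ and let $A_z$ be its set of contacts in the block $z$. Since $|A_z|\le8\Gamma L$,
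$$e^{\chi\sum_x\delta_x\delta_x'}\le\prod_z\Big(1+e^{8\Gamma\chi L}\sum_{x\in A_z}\delta_x\Big).$$
We apply \eqref{chess} to the integral over $\phi$. For large $N$ this gives
$$\frac{\bbE Y^2}{(\bbE Y)^2}\le\Big(1+\frac{8\Gamma Le^{8\Gamma\chi L}N^{-c_2}}{\|\cG\|}\Big)^k\le\exp\big(kN^{-c_2/3}\big),$$
and by the Paley--Zygmund inequality
\begin{equation}\label{PZ}
\bbP\big(Y\ge\tfrac12\bbE Y\big)\ge\tfrac14\exp\big(-kN^{-c_2/3}\big).
\end{equation}

Now partition the torus into $k$ half-open blocks and reveal $\omega$ one block at a time. Replacing $\omega$ by $\omega'$ in one block changes $\log Y$ by at most $8\Gamma L\beta\max|\omega_x-\omega'_x|$, where the maximum is over $4N^2$ sites. By \eqref{moments} and Jensen's inequality, each martingale increment $d$ of $\log Y$ satisfies $\bbE[e^{c|d|/(\log N)^2}\,|\,\text{past}]\le2$. Bernstein's inequality for martingales gives
$$\bbP\big(\log Y\ge\bbE\log Y+k\big)\le\exp\big(-ck/(\log N)^4\big).$$
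For $N$ large and $n\to\infty$, this is smaller than the right side of \eqref{PZ}. Therefore $\bbE\log Y\ge\log(\frac12\bbE Y)-k$.

On $\cG^*$ there are at least $kL/4$ contacts. Hence \eqref{transfer} yields, for all $h>0$ and all $N$ larger than a constant independent of $h$,
\begin{equation}
4N^2\,\tf(\beta,h)\ge\tfrac14\zeta h\log N-3\log\log N-1 .
\end{equation}
For $N:=\lceil\exp(20|\log h|/(\zeta h))\rceil$ and $h$ small, the right side exceeds one.\qed

\section{The lower bound for flat interfaces}\label{sec:flat}

In this section we are in case (Z) and the interface is flat. We place it at a height where the density of contacts is slightly smaller than $h$, and we forbid large excitations. This is the strategy of \cite{Lac2}. Here the estimates have to come from Theorem \ref{lammers}(i), since no cluster expansion is available up to $J_c$.

\subsection{High points}

The \emph{diameter} of a sign cluster is that of its set of vertices. The correlation of $\sign(\phi_x)$ and $\sign(\phi_y)$ is the probability that $x$ and $y$ are in the same cluster. So Theorem \ref{lammers}(i) and (M2) give, uniformly in $D$ and $x$,
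\begin{equation}\label{decay}
\bP_D(\text{the cluster of $x$ has diameter at least }\ell)\le Ce^{-c\ell}.
\end{equation}
The heights have bounded variance and their most likely value is zero, so $q_0:=\inf_{D,x}\bP_D(\phi_x=0)$ is positive.

At low temperature, a peak of height $t$ has a cost of order $t^2/\log t$ \cite{LMS}. The next lemma gives a bound of this kind throughout the flat phase, and shows that a wide peak is much less likely.

\begin{lemma}\label{plateau}
For every box $\Lambda$, every large integer $t$ and every set $A$ with $1\le|A|\le t^2$,
$$\bP_\Lambda(\phi\ge t\text{ on }A)\le\exp\Big(-\frac{ct^2}{\log(2t^2/|A|)}\Big).$$
\end{lemma}

\begin{proof}
We first prove that for large $r$ and every domain $D$,
\begin{equation}\label{circuit}
\bP_D(B_r\subset D_1)\le e^{-cr}.
\end{equation}
Let $\Sigma:=\sum_{x\in B_r}\sign(\phi_x)$. Given $D_1\supset B_r$, each term has mean $\bP_{D_1}(\phi_x\ge0)-\bP_{D_1}(\phi_x\le-2)\ge q_0$. Hence
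$$\bP_D\big(\Sigma\ge\tfrac12q_0|B_r|\big)\ge\tfrac12q_0\,\bP_D(B_r\subset D_1).$$
Call a cluster large if its diameter exceeds $\sqrt r$, and let $\Delta$ be the sum of the diameters of the large clusters which meet $B_r$. Revealing the clusters one at a time and using \eqref{decay}, we find $\bE_D[e^{c\Delta}]\le(1+Ce^{-c\sqrt r})^{|B_r|}\le2$. These clusters contain at most $4\Delta^2$ vertices, so they contribute less than $q_0|B_r|/4$ to $\Sigma$, except with probability $Ce^{-cr}$. The other clusters have at most $4r$ vertices each and, given $|\phi|$, independent signs. By Hoeffding's inequality the same bound holds for their contribution. This proves \eqref{circuit}.

Take now for $D$ the interior of $\Lambda$, and let $s:=\lfloor t/2\rfloor$. Using \eqref{circuit} $s$ times, the probability that $B_t(x)\subset D_s$ for some $x\in A$ is at most $t^2e^{-cts}$. Outside this event, \eqref{green} gives
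$$|A|^{-2}\sum_{x,y\in A}G_{D_s}(x,y)\le C\log(2t^2/|A|).$$
Given $D_s$, the average of $\phi$ on $A$ is at most $s$ plus the average of a field with law $\bP_{D_s}$. We conclude with \eqref{domin}.
\end{proof}

\subsection{Choosing the height}

Fix $\eta\in(0,1)$. Set $R:=\lceil|\log h|^2\rceil$ and $q(t):=\bP_{B_R}(\phi_0=t)$. For all large $t\le R$ we have
\begin{equation}\label{qbounds}
e^{-Ct^2/\log t}\le q(t)\le e^{-ct^2/\log t}\qquad\text{and}\qquad q(t+1)\ge e^{-Ct}q(t).
\end{equation}
The upper bound is Lemma \ref{plateau}, and holds also for $t>R$. For the lower bound, apply \eqref{shift} to $f=\delta_0$ and $v_x:=\lceil t(1-2\log(1+|x|)/\log t)_+\rceil$, whose energy is at most $Ct^2/\log t$. For the last inequality, \eqref{shift} with $v=\ind_{\{0\}}$ shows that the even sequence $\log q(t)+2Jt^2$ is convex, and hence nondecreasing for $t\ge0$.

From now on, $t$ is the largest integer such that $q(t)\ge h^{1+\eta}$. By \eqref{qbounds}, $t^2/\log t$ is of order $|\log h|$, and
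\begin{equation}\label{pq}
q(t)=h^{1+\eta+o(1)},\qquad p:=\bP_{B_R}(|\phi_0|\ge t)=h^{1+\eta+o(1)}.
\end{equation}
Let $K:=\lceil t^{2-\zeta}\rceil$ for a small fixed $\zeta>0$, so that $K\log R=o(|\log h|)$. Let $\cA$ be the event that for every $x\in\mathring\Lambda_n$:
\begin{itemize}
\item the sign cluster of $x$ has diameter less than $R$;
\item fewer than $2K$ sites $y\in B_R(x)$ satisfy $|\phi_y|\ge t$.
\end{itemize}
By Lemma \ref{plateau}, the second condition fails at a given $x$ with probability at most $2|B_R|^K\exp(-ct^2/(1+\zeta\log t))$. We choose $\zeta$ so small that this is less than $h^5$ for small $h$. By \eqref{decay} the same bound holds for the first condition. All these conditions are decreasing in $|\phi|$, and (M1) gives
\begin{equation}\label{costA}
\bP_n(\cA)\ge e^{-4h^5n^2}.
\end{equation}

Under $\bP_{n+2}$, the field equals $-t$ on the whole of the first interior layer with probability at least $e^{-Ct^2n}q_0^{4n}$, again by (M1). Restricting the partition function to this event, we obtain
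\begin{equation}\label{flatY}
\tf(\beta,h)\ge\limsup_{n\to\infty}\frac{\bbE\log Y}{n^2},\qquad Y:=\bE_n\Big[\ind_\cA\,e^{\sum_x(\beta\omega_x-\lambda(\beta)+h)\ind_{\{\phi_x=t\}}}\Big].
\end{equation}

\subsection{Proof of the lower bound in Theorem \ref{main}(ii)}

We estimate first $\log\bbE Y$ and then the loss due to the disorder.

By \eqref{costA}, the measures $\bP_n(\,\cdot\,|\cA)$ define a state with entropy $4h^5$, and $\av{\delta_0}\ge q_0$ by (M1). By (M3), Lemma \ref{entropy}(iii) applies in $B_R$ to $f=q(t)\delta_0$ and $f'=\ind_{\{|\phi_0|=t\}}$, with $\cF_x$ generated by $|\phi|$ outside $\mathring B_R(x)$. Using the symmetry $\phi\mapsto-\phi$, we get $\av{\ind_{\{\phi_0=t\}}}\ge q_0q(t)/10$ for small $h$. By Jensen's inequality,
\begin{equation}\label{gain}
\mathrm{Lim}\ n^{-2}\log\bbE Y\ge hq_0q(t)/10-4h^5=h^{2+\eta+o(1)}.
\end{equation}

We now reveal the environment site by site, as is customary for directed polymers \cite{CSY}. Enumerate $\mathring\Lambda_n$ as $x_1,x_2,\dots$ and let $Y_j:=\bbE[Y|\omega_{x_1},\dots,\omega_{x_j}]$. Then
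$$Y_j/Y_{j-1}=1+\xi_j\,\mu_j(\phi_{x_j}=t),\qquad \xi_j:=e^{\beta\omega_{x_j}-\lambda(\beta)}-1 .$$
Here $\mu_j$ is the probability measure proportional to $\ind_\cA\exp(\sum_yv_y\ind_{\{\phi_y=t\}})\bP_n$, with $v_y:=h+\beta\omega_y-\lambda(\beta)$ for $y\in\{x_1,\dots,x_{j-1}\}$ and $v_y:=h$ otherwise. It is independent of $\xi_j$. For $u\in[0,1]$ we have $\bbE\log(1+u\xi_j)\ge-Cu^2$. Indeed, for $u\le1/2$ we can use $\log(1+z)\ge z-z^2$, and for $u>1/2$ we can use $\log(1+u\xi_j)\ge u\log(1+\xi_j)$. Therefore
\begin{equation}\label{mart}
\bbE\log Y\ge\log\bbE Y-C\sum_j\bbE\big[\mu_j(\phi_{x_j}=t)^2\big].
\end{equation}

Write $x=x_j$. Reveal the field outside the interior of $B_R(x)$, together with the sign clusters of the vertices of $\partial B_R(x)$. Let $D$ be the remaining domain. On $\cA$, the site $x$ is in none of the revealed clusters. Under $\mu_j$, the conditional law of the field in $D$ is proportional to $\ind_\cA\exp(\sum_{y\in D}v_y\ind_{\{\phi_y=t\}})\bP_D$, where $\cA$ is now a decreasing event for $|\phi|$ in $D$. By (M1), (M2) and Lemma \ref{plateau},
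$$\bP_D\big(\cA,\ |\phi_x|\ge t\big)\le p\,\bP_D(\cA),\qquad\bP_D\big(\cA,\ |\phi_y|<t\text{ for all vertices }y\in D\big)\ge\tfrac12\bP_D(\cA).$$
The exponential weight is equal to one on the second event. On the first, it involves fewer than $2K$ sites of $B_R(x)$. Hence
$$\mu_j(\phi_x=t)\le2p\max_{A\subset B_R(x),\ |A|\le2K}\ e^{\sum_{y\in A}v_y}.$$
We square this inequality and bound the maximum by a sum. Since $\bbE[e^{2v_y}]\le e^{2h+\chi}$ and $K\log R=o(|\log h|)$, \eqref{pq} gives
\begin{equation}\label{loss}
\bbE\big[\mu_j(\phi_x=t)^2\big]\le4p^2\big(1+|B_R|e^{2h+\chi}\big)^{2K}=h^{2+2\eta+o(1)}.
\end{equation}
By \eqref{flatY}--\eqref{loss}, we have $\tf(\beta,h)\ge h^{2+\eta+o(1)}$. Since $\eta$ is arbitrary, the proof of Theorem \ref{main} is complete.\qed

\appendix

\section{Proof of Lemma \ref{nash}}\label{app}

We recall Nash's estimates on the lattice \cite{GOS,DD}. Consider on $\Z^2$ the equation
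\begin{equation}\label{parab}
\partial_tw_t(x)=\sum_{z\sim x}b_t(x,z)\big(w_t(z)-w_t(x)\big),
\end{equation}
with symmetric coefficients $b_t(x,z)\in[c_-,c_+]$. There are $C$ and $\alpha>0$, depending only on $c_\pm$, with the following properties. The fundamental solution after a time $u$ is at most $C/(1+u)$. If $w$ solves \eqref{parab} in $[t-\ell^2,t]\times\mathring B_\ell$ and $|w|\le M$ on $[t-\ell^2,t]\times B_\ell$, then
\begin{equation}\label{holder}
|w_t(y)-w_t(0)|\le CM(|y|/\ell)^\alpha\qquad\text{for }y\in B_\ell .
\end{equation}
We take $K\ge1+1/\alpha$.

After subtracting a constant we may assume that $|\hat\phi|\le r$. Following Funaki and Spohn \cite{FuS}, consider in $\mathring B_R$ the Langevin dynamics
$$\mathrm d\phi_t(x)=\Big(\sum_{z\sim x}V'\big(\phi_t(z)-\phi_t(x)\big)+a\ind_{\{x=0\}}\Big)\mathrm dt+\sqrt2\,\mathrm dW_t(x),$$
started from zero and with boundary condition $\hat\phi$. Let $\phi'_t$ be driven by the same Brownian motions, with $a=0$ and zero initial and boundary values. By uniform convexity, the mean of $\phi_t$ converges to the mean of $\mu_a$. By symmetry $\phi_t'$ is centered. It is thus enough to bound $|w_t(y)-w_t(0)|$ for large $t$, where $w:=\phi-\phi'$.

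The function $w$ solves \eqref{parab} with the source $a\ind_{\{x=0\}}$, for coefficients which are averages of $V''$. Write $w=w^1+aw^2$, where $w^1$ has boundary values $\hat\phi$ and no source, and $w^2$ has zero boundary values and a unit source. By the maximum principle $|w^1|\le r$. So \eqref{holder} gives $|w^1_t(y)-w^1_t(0)|\le Cr(r/R)^\alpha\le C$ for $t\ge R^2$.

By Duhamel's formula $w_t^2=\int_0^tp_u\,\mathrm du$, where $p_u$ is the value at time $t$ of the solution with zero boundary values which equals $\ind_{\{0\}}$ at time $t-u$. The bound on the fundamental solution and the Poincar\'e inequality in $B_R$ give $0\le p_u\le C(1+u)^{-1}e^{-cu/R^2}$. The range $u\le4r^2$ therefore contributes at most $C\log r$. For $u>4r^2$ we apply \eqref{holder} with $\ell=\min(\lfloor\sqrt{u/2}\rfloor,R)$ and obtain
$$\int_{4r^2}^t|p_u(y)-p_u(0)|\,\mathrm du\le C\int_{4r^2}^\infty\Big(\frac r{\min(\sqrt u,R)}\Big)^\alpha e^{-cu/R^2}\,\frac{\mathrm du}u\le C .$$
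Altogether $|w_t(y)-w_t(0)|\le C(1+|a|)\log r$.\qed

\end{document}
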